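\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbK}{\mathbb K}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\pH}{{}^p\mathcal H}
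\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Deformation of Kummer Sheaves and Tannaka Groups of Type $E$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct simple perverse sheaves on complex abelian varieties whose Tannaka groups for convolution are the exceptional groups $E_7$ and $E_8$. They arise by deforming tensor constructions on a rank one local system on a punctured curve.

First, we realize $E_6$, $E_7$ and $E_8$ on the Jacobian of every smooth plane quartic, and $E_8$ on the Jacobian of every non-hyperelliptic curve of genus four with a vanishing theta-null.

Second, we show that these groups pass to quotients of the Jacobian. Hence every connected simple group of type $E$ is a Tannaka group on every complex abelian surface and threefold.
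\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Tannakian categories of perverse sheaves under convolution were constructed by Gabber-Loeser \cite{GL} on tori and by Kr\"amer-Weissauer \cite{KW} on complex abelian varieties. They attach to a perverse sheaf $P$ on an abelian variety $A$ an algebraic group $G(P)$, its \emph{Tannaka group}, with a faithful representation of dimension $\chi(A,P)$. These groups control the monodromy of families of subvarieties (see \cite{LS,JKLM}), and their analogues over finite fields control the distribution of character sums (see \cite{Katz,FFK}).

The inverse Galois problem of this theory asks which groups arise. Classical groups are abundant. For exceptional groups on abelian varieties, the following is known:
\begin{enumerate}[wide]
\item The group $G_2$ arises on elliptic curves (see \cite{CDRS}).
\item The group $E_6$ arises on the intermediate Jacobians of smooth cubic threefolds, which have dimension five (see \cite{Kr16}).
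\item Under mild assumptions, the Fano surfaces of these threefolds are the only smooth subvarieties of abelian varieties with an exceptional Tannaka group (see \cite{KLM}).
\end{enumerate}
To our knowledge, the literature contains no perverse sheaf on an abelian variety with Tannaka group of type $E_7$ or $E_8$.

We solve the inverse problem for these two types. Both arise on simple abelian varieties of dimension greater than one, and in dimensions two and three the abelian variety can be arbitrary. We now state the results and outline the method.

\medskip
\paragraph*{\bfseries Groups of type $E$ on Jacobians}

The symbols $E_6$, $E_7$, $E_8$ denote the simply connected complex groups.

\begin{theorem}[see Theorem \ref{thm:jacobians}]\label{thm:intro1}
Let $C$ be a smooth projective complex curve with Jacobian $J$.
\begin{enumerate}[wide]
\item If $C$ is a plane quartic, then each of $E_6$, $E_7$, $E_8$ is the Tannaka group of a simple perverse sheaf on $J$. For $E_6$ (resp.\ $E_7$), one can take the intermediate extension of a local system of rank one (resp.\ two) on a dense open subset of a theta divisor.
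\item If $C$ is non-hyperelliptic of genus four with a vanishing theta-null, then $E_8$ is the Tannaka group of the intermediate extension of an irreducible local system of rank two on a dense open subset of a theta divisor.
\end{enumerate}
\end{theorem}

The proof starts from the decompositions
\[
\mathfrak e_7=\mathfrak{sl}_8\oplus\wedge^4\bbC^8,\qquad
\mathfrak e_8=\mathfrak{sl}_9\oplus\wedge^3\bbC^9\oplus(\wedge^3\bbC^9)^\vee,
\]
and has three steps:
\begin{enumerate}[wide]
\item A rank one local system on a punctured curve gives a perverse sheaf $V$ on $J$ with Tannaka group $\SL_n$. The iterated extensions of summands of its convolution powers form a Tannakian category. The cohomology of its group $\Pi$ in degrees one and two is controlled by costalks at the origin. For $\wedge^kV$, these costalks are cohomology groups of hyperplane complements in linear systems on $C$ (see Section \ref{sec:kummer}).
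\item We place the punctures so that $\wedge^4V$ for $n=8$, or $\wedge^3V$ for $n=9$, has nonzero first cohomology. Then we deform $\Pi\to\SL_n\to E_{n-1}$ to a homomorphism over $\bbC[\![t]\!]$ with Zariski dense image. For $E_8$ on a plane quartic the costalks allow obstructions, and we get around them by commutative algebra (see Section \ref{sec:dense}).
\item We show that such a homomorphism comes from perverse sheaves with coefficients in the field of Puiseux series, which is isomorphic to $\bbC$ (see Section \ref{sec:lattices}).
\end{enumerate}

\medskip
\paragraph*{\bfseries Abelian surfaces and threefolds}

After a very general character twist, the groups above are preserved by direct image to any nonzero quotient of $J$ (see Proposition \ref{prop:quotient}). This gives our main theorem.

\begin{theorem}[see Theorem \ref{thm:main}]\label{thm:intro2}
Let $A$ be any complex abelian variety of dimension two or three, and let $G$ be a simply connected or adjoint group of type $E_6$, $E_7$ or $E_8$. Then there is a simple perverse sheaf $P$ on $A$ with $G(P)\simeq G$.
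\end{theorem}

Our perverse sheaves have complex coefficients. We do not claim that they are of geometric origin, and we do not treat the types $F_4$ and $G_2$.

\medskip
\paragraph*{\bfseries Related works}

The question whether exceptional groups arise from subvarieties was raised by Kr\"amer \cite{Kr16}, who found the example of type $E_6$. It is applied to local systems in Kr\"amer-Litt-Maculan \cite{KLiM}. A smooth subvariety with trivial stabilizer gives a minuscule representation \cite{Kr22}, which excludes $E_8$. For results excluding $E_7$, see \cite{KLM,KM}. The theta divisor of a plane quartic is smooth, so Theorem \ref{thm:intro1} shows that $E_7$ does appear on a smooth subvariety once ramified coefficients are allowed.

The description of exterior convolution powers of a curve by symmetric products is due to Weissauer \cite{WeBN}. To determine the group of $V$ we use Larsen's alternative \cite{Larsen} and Deligne's computation of the determinant of cohomology in rank one \cite{Del}. The deformation theory is that of Schlessinger \cite{Sch} and Mazur \cite{Maz}, and comparing a known component with a lower bound for the dimension of a deformation ring is a familiar device for Galois representations. The use of very general twists in Proposition \ref{prop:quotient} is close to the normality arguments in \cite{LS,JKLM}, and the case of an isogeny is contained in \cite{Kr22}.

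\section{Review of convolution of perverse sheaves}\label{sec:review}

In this section, we collect the facts about convolution that we need, and single out subcategories on which no localization is necessary.

Let $A$ be a complex abelian variety and $\Lambda$ a field isomorphic to $\bbC$. We use the analytic topology and algebraic stratifications, and all sheaf operations are derived. The convolution $P*P'\coloneqq\mathrm{sum}_*(P\boxtimes P')$ makes $D^b_c(A,\Lambda)$ a rigid symmetric monoidal category. Its unit $\one$ is the skyscraper sheaf $\delta_0$, and the dual of $P$ is $P^\vee=(-1)^*\mathbb DP$. Hypercohomology, direct image under a homomorphism, and tensor product with the rank one local system $L_\chi$ of a character $\chi$ of $\pi_1(A)$ are tensor functors (see \cite[\S 4]{KW}).

A perverse sheaf is \emph{negligible} if its Euler characteristic is zero. The quotient of $\Perv(A,\Lambda)$ by the negligible objects is a neutral Tannakian category, and $G(P)$ is the group of the tensor subcategory generated by $P$ (see \cite{KW} and \cite[\S 1]{Kr22}). We will use the following known results.

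\begin{theorem}\label{thm:known}
Let $P\in\Perv(A,\bbC)$, and let $f\colon A\to A'$ be a surjective homomorphism of abelian varieties.
\begin{enumerate}[wide]
\item \textup{(\cite[Theorems 1.1, 2.1]{KW})} For $\chi$ outside a proper Zariski closed subset of $\Hom(\pi_1(A),\bbC^*)$, we have $H^i(A,P\otimes L_\chi)=0$ for $i\ne0$, and $f_*(P\otimes L_\chi)$ is perverse.
\item \textup{(\cite{WeConn}, \cite[\S 1]{Kr22})} The group of connected components of $G(P)$ is abelian.
\item \textup{(\cite{BBD} for geometric origin, \cite{Dri,Gai} or \cite{Sab,Moc} in general)} The direct image of a semisimple perverse sheaf under a morphism of complex projective varieties is a direct sum of shifts of simple perverse sheaves.
\end{enumerate}
\end{theorem}

\begin{definition}\label{def:admissible}
A full subcategory $\cS\subset\Perv(A,\Lambda)$ is \emph{admissible} if it contains $\one$, is closed under direct sums, subquotients, convolution and duals, and $H^i(A,P)=0$ for all $P\in\cS$ and $i\neq0$. We write
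\[
\omega(P)\coloneqq H^0(A,P),\qquad h^i(P)\coloneqq\dim\Hom_{D^b_c(A,\Lambda)}(\one,P[i]).
\]
\end{definition}

\begin{lemma}\label{lem:admissible}
Let $\cS$ be admissible and $P\in\cS$.
\begin{enumerate}[wide]
\item The functor $\omega$ identifies $\cS$ with $\Rep\Pi$ for an affine group scheme $\Pi$, and $G(P)$ is the image of $\Pi$ in $\GL(\omega(P))$.
\item If $\cS$ is closed under extensions, then $H^1(\Pi,\omega(P))=\Hom(\one,P[1])$ functorially in $P$, and $\dim H^2(\Pi,\omega(P))\le h^2(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The category $\cS$ is a rigid abelian tensor category with $\End(\one)=\Lambda$, and $\omega$ is an exact tensor functor. So $\omega$ is faithful and $\cS\simeq\Rep\Pi$ by \cite[Proposition 1.19, Theorem 2.11]{DM}. In particular, no nonzero subquotient of an object of $\cS$ is negligible. Hence the functor from $\cS$ to the quotient category is fully faithful, and its image is closed under subquotients. This proves (1).

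In (2), both $H^1(\Pi,\omega(P))$ and $\Hom(\one,P[1])$ classify extensions of $\one$ by $P$. An injective $\Pi$-module is a union of finite dimensional submodules, and cohomology commutes with such unions. So any finite dimensional subspace of $H^2(\Pi,\omega(P))$ is killed by some monomorphism $P\to P'$ in $\cS$. It then lies in the cokernel of
\[
\Hom(\one,P'[1])\longrightarrow\Hom(\one,(P'/P)[1]),
\]
and this cokernel embeds in $\Hom(\one,P[2])$.
\end{proof}

\begin{definition}\label{def:occurs}
A connected semisimple group $G$ \emph{occurs on $A$} if there is a tensor equivalence $W\mapsto P_W$ from $\Rep G$ to an admissible subcategory of $\Perv(A,\bbC)$.
\end{definition}

In that case $P_W$ is simple whenever $W$ is irreducible, and $G(P_W)$ is the image of $G$ in $\GL(W)$.

\section{Kummer sheaves on Jacobians}\label{sec:kummer}

In this section, we construct the group $\Pi$ whose representations we will deform, and compute the costalks that control its cohomology (see Proposition \ref{prop:table}).

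\begin{notation}\label{not:curve}
Let $C$ be a smooth projective non-hyperelliptic curve of genus $g\ge3$, with canonical class $K_C$ and Jacobian $J=\Pic^0(C)$. We fix the following data:
\begin{enumerate}[wide]
\item A reduced divisor $S$ of degree $s\ge2$. Put $U\coloneqq C\setminus S$ and $n\coloneqq2g-2+s$.
\item A rank one local system $L$ of finite order on $U$, whose monodromy $\lambda_x$ around each $x\in S$ is different from $1$. Any such roots of unity with product $1$ can be prescribed.
\item A class $e\in\Pic^1(C)$ with $ne=K_C+S$.
\item A point $b\in J$ which is zero or of infinite order.
\end{enumerate}
Let $U^{(k)}$ be the $k$-th symmetric product, and let $a_k\colon U^{(k)}\to J$ send $D$ to $D-ke$. Since $\lambda_x\ne1$ for all $x\in S$, we have a simple perverse sheaf
\[
V\coloneqq a_{1!}L[1]=a_{1*}L[1],
\]
which we call a \emph{Kummer sheaf}. Let $\cS\subset\Perv(J,\bbC)$ consist of the perverse sheaves all of whose composition factors appear in the objects
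\[
T_{i,j,l}\coloneqq V^{*i}*(V^\vee)^{*j}*\delta_{lb},\qquad i,j\ge0,\quad l\in\bbZ.
\]
\end{notation}

\begin{lemma}\label{lem:S}
The objects $T_{i,j,l}$ are semisimple perverse sheaves. The category $\cS$ is admissible and closed under extensions. Its group is a semidirect product $\Pi=\Pi_u\rtimes G_0$, where $\Pi_u$ is prounipotent and $G_0\coloneqq G(V\oplus\delta_b)$ is reductive.
\end{lemma}

\begin{proof}
The object $T_{i,j,l}$ is both the $!$-direct image and the $*$-direct image of a local system in degree $-i-j$ under an affine morphism $U^{i+j}\to J$. So it is perverse by Artin's theorem \cite[\S 4.1]{BBD}, and semisimple by Theorem \ref{thm:known}(3). The cohomology of $V$ is $H^1_c(U,L)$, which has dimension $n$ and sits in degree $0$. By the K\"unneth formula, the summands of $T_{i,j,l}$ have cohomology only in degree $0$.

The dual of such a summand, and the convolution of two of them, are direct sums of such summands. Induction on the length shows that $\cS$ is admissible, and it is closed under extensions by definition. Its semisimple objects form the tensor subcategory generated by $V\oplus\delta_b$. Hence $G_0$ is reductive, and the kernel $\Pi_u$ of $\Pi\to G_0$ acts trivially on all simple objects, so it is prounipotent. The surjection splits by the Levi decomposition of affine group schemes in characteristic zero \cite{HM}.
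\end{proof}

We fix such a splitting from now on.

\subsection{Exterior powers}

The local system $L^{\boxtimes k}$ on $U^k$ descends to a rank one local system $L^{(k)}$ on $U^{(k)}$, the sheaf of $\mathfrak S_k$-invariants in its direct image. Since $V$ sits in odd degree, the permutation action on $V^{*k}$ is the geometric action twisted by the sign character. Therefore
\begin{equation}\label{eq:wedge}
\wedge^kV=a_{k!}L^{(k)}[k]=a_{k*}L^{(k)}[k].
\end{equation}

\begin{remark}\label{rem:monodromy}
The complement of $U^{(k)}$ in $C^{(k)}$ is the normal crossing divisor with components $x+C^{(k-1)}$ for $x\in S$, and $L^{(k)}$ has monodromy $\lambda_x$ around $x+C^{(k-1)}$. Let $|D|$ be a complete linear system of degree $k$ with no base point in $S$. Then $x+C^{(k-1)}$ cuts out a reduced hyperplane $Z_x\subset|D|$. So the fiber of $a_k$ over $D-ke$ is $|D|\setminus\bigcup_xZ_x$. The monodromy of $L^{(k)}$ around a hyperplane $Z\subset|D|$ is the product of the $\lambda_x$ with $Z_x=Z$.
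\end{remark}

\begin{lemma}\label{lem:G0}
We have $G(V)=\SL_n$. Hence $G_0=\SL_n$ if $b=0$, and $G_0=\SL_n\times\bbG_m$ otherwise.
\end{lemma}

\begin{proof}
Since $C$ is not hyperelliptic, the difference map $C\times C\to J$ is finite and injective over $J\setminus\{0\}$. So the restriction of $V*V^\vee$ to $J\setminus\{0\}$ is simple. As $V*V^\vee$ is semisimple and $\Hom(\one,V*V^\vee)=\End(V)=\bbC$, it is the direct sum of $\one$ and a simple object. Thus $G(V)$ acts irreducibly on $\mathfrak{sl}_n$, and its Lie algebra either contains $\mathfrak{sl}_n$ or consists of scalars. In the second case, the action on $\mathfrak{sl}_n$ factors through the group of components, which contradicts Theorem \ref{thm:known}(2). So $G(V)\supset\SL_n$.

Let $D\ne K_C+S$ be a divisor class of degree $n$. Then $H^1(C,\cO_C(D-S))=0$, so the evaluation of sections of $\cO_C(D)$ along $S$ is surjective. By Remark \ref{rem:monodromy}, the fiber of $a_n$ over $D-ne$ is $\bbG_m^{s-1}\times\bbA^{g-1}$, and $L^{(n)}$ is nontrivial on each factor $\bbG_m$. Since $s\ge2$, its cohomology with compact support vanishes. By \eqref{eq:wedge}, the perverse sheaf $\wedge^nV$ is supported at $K_C+S-ne=0$. It has Euler characteristic one, so it equals $\one$, and $G(V)=\SL_n$.

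If $b$ has infinite order, then $G(\delta_b)=\bbG_m$. A subgroup of $\SL_n\times\bbG_m$ which surjects onto both factors is the whole group, because $\SL_n$ is perfect.
\end{proof}

\begin{lemma}\label{lem:costalk}
Let $\fg_0$ be the Lie algebra of $G_0$.
\begin{enumerate}[wide]
\item We have $\dim H^1(\Pi,\fg_0)=2g+s-1$ and $H^2(\Pi,\fg_0)=0$.
\item Let $r\coloneqq\dim|ke-b|$ and $F\coloneqq|ke-b|\cap U^{(k)}$. For every local system $\cE$ on $U^{(k)}$, we have functorially in $\cE$
\[
\Hom\big(\one,(a_{k*}\cE[k]*\delta_b)[i]\big)=H^{i+2r-k}(F,\cE).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By adjunction,
\[
\Hom(\one,V*V^\vee[i])=\Hom(a_{1!}L,a_{1*}L[i])=H^i(U,\bbC).
\]
The representations $\fg_0$ and $\omega(V*V^\vee)$ agree up to trivial summands, and $h^i(\one)=0$ for $i>0$. So (1) follows from Lemma \ref{lem:admissible}(2).

The left hand side of (2) is the $i$-th cohomology of the costalk of $a_{k*}\cE[k]$ at $-b$. By base change this costalk is $R\Gamma(F,i_F^!\cE[k])$, where $i_F\colon F\hookrightarrow U^{(k)}$ is the inclusion. Since $F$ is smooth of codimension $k-r$, we have $i_F^!\cE=\cE|_F[2r-2k]$.
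\end{proof}

\subsection{Four configurations}

\begin{definition}\label{def:config}
We consider the following choices of the data in Notation \ref{not:curve} and of an integer $k$. In each case we put $M\coloneqq\wedge^kV*\delta_b$.
\begin{enumerate}[wide,label=(\alph*)]
\item The curve $C$ is a plane quartic, and $x_1+x_2+p+q$ is a reduced line section with $p-q$ of infinite order. A very general line has this property. Put $S=x_1+x_2$ and $k=3$. Choose $e$ with $6e=K_C+S$, and put $b=3e-K_C+p$. Then $2b=p-q$, so $b$ has infinite order.
\item The curve $C$ is a plane quartic, and $S$ is its intersection with a transversal line $\ell$. Put $k=4$ and $b=0$, and choose $e$ with $4e=K_C$.
\item The curve $C$ has genus four and a vanishing theta-null $\vartheta$. Thus $2\vartheta=K_C$, and $|\vartheta|$ is a base point free pencil of degree three. Let $S$ be a reduced member of $|\vartheta|$. Put $k=3$ and $b=0$, and choose $e$ with $3e=\vartheta$.
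\item The curve $C$ is a plane quartic and $p\in C$ is a general point. The tangent line at $p$ cuts out $2p+y_1+y_2$, and a general line through $p$ cuts out $p+x_1+x_2+x_3$. Put $S=x_1+x_2+x_3+y_1+y_2$, $k=3$ and $b=0$, and choose $e$ with $3e=K_C-p$. We take $\lambda_{x_i}=\exp(2\pi\sqrt{-1}/3)$ and $\lambda_{y_j}=-1$.
\end{enumerate}
\end{definition}

The condition $ne=K_C+S$ holds in all four cases. For instance, in (d) we have $K_C+S=K_C+(K_C-p)+(K_C-2p)=9e$.

\begin{proposition}\label{prop:table}
The four configurations have the following invariants.
\[
\begin{array}{c|c|c|c}
 &G_0&h^1(M)=h^1(M^\vee)&h^2(M)=h^2(M^\vee)\\ \hline
\textup{(a)}&\SL_6\times\bbG_m&1&0\\
\textup{(b)}&\SL_8&2&0\\
\textup{(c)}&\SL_9&1&0\\
\textup{(d)}&\SL_9&1&1
\end{array}
\]
\end{proposition}

\begin{proof}
The groups are given by Lemma \ref{lem:G0}. For the other columns we apply Lemma \ref{lem:costalk}(2) and Remark \ref{rem:monodromy}.

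In (a), (c) and (d), the system $|ke-b|$ is the base point free pencil $|K_C-p|$ or $|\vartheta|$. So $h^i(M)=\dim H^{i-1}(F,L^{(3)})$. In (a) and (c), the set $S$ lies in one member of the pencil, so $F\simeq\bbA^1$. In (d), it meets exactly the two members $x_1+x_2+x_3$ and $p+y_1+y_2$, so $F\simeq\bbG_m$. Since $\lambda_{x_1}\lambda_{x_2}\lambda_{x_3}=1$, the local system $L^{(3)}$ is trivial on $F$.

In (b), we have $r=2$ and $h^i(M)=\dim H^i(F,L^{(4)})$, where $F$ is the set of lines in the plane that avoid $S$. Intersection with $\ell$ makes $F$ an $\bbA^1$-bundle over $\ell\setminus S$, a sphere with four punctures. The local system $L^{(4)}$ is nontrivial on $F$. So its cohomology has dimension $2$ and sits in degree $1$.

Finally, $(-1)^*M^\vee$ is obtained from $M$ by replacing $L$ with $L^{-1}$, which does not affect these computations.
\end{proof}

\section{From formal representations to perverse sheaves}\label{sec:lattices}

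In this section, $A$ is any complex abelian variety, and $\cS\subset\Perv(A,\bbC)$ is an admissible subcategory closed under extensions, with group $\Pi$. We turn formal deformations of representations of $\Pi$ into perverse sheaves.

\begin{notation}
Let $\cO\coloneqq\bbC[\![t]\!]$, and let $\bbK\coloneqq\bigcup_d\bbC(\!(t^{1/d})\!)$ be the algebraic closure of its fraction field. If $G$ is a linear algebraic group and $B$ is an Artin local $\bbC$-algebra with residue field $\bbC$, we view $G(B)$ as a complex algebraic group. If $B$ is a complete noetherian local $\bbC$-algebra with residue field $\bbC$, a homomorphism $\Pi\to G(B)$ means a compatible system of homomorphisms of group schemes modulo the powers of the maximal ideal.

A \emph{formal representation} of $\Pi$ is a free $\cO$-module of finite rank with an action in this sense. A homomorphism $\rho\colon\Pi\to G(\cO)$ is \emph{dense} if $\rho(\Pi(\bbC))$ is Zariski dense in $G_\bbK$.
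\end{notation}

\begin{theorem}\label{thm:algebraize}
Let $G$ be a connected semisimple group, and $\rho\colon\Pi\to G(\cO)$ a dense homomorphism with reduction $\rho_0\colon\Pi\to G$. Then $G$ occurs on $A$. Moreover, $P_W$ has the same stalkwise Euler characteristics, and hence the same support, as the object of $\cS$ corresponding to $\rho_0^*W$.
\end{theorem}

We use the usual perverse t-structure on $D^b_c(A,\cO)$, whose heart is noetherian (see \cite[Chapter 3]{Ach}). We also use the following fact from \cite[\S 8.1]{KS}. Given a finite triangulation of $A$, the bounded complexes whose cohomology sheaves are constant on the open simplices form the bounded derived category of representations of the finite poset of simplices.

\begin{definition}
A \emph{lattice} is an object $Q\in D^b_c(A,\cO)$ such that $Q\otimes^L_\cO\bbC$ belongs to $\cS$.
\end{definition}

Convolution and duality over $\cO$ commute with $\otimes^L_\cO\bbC$, so they preserve lattices.

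\begin{lemma}\label{lem:lattice}
A lattice $Q$ is perverse, and $t$ acts on it by a monomorphism. The complex $R\Gamma(A,Q)$ is a free $\cO$-module $\omega(Q)$ in degree $0$, and is naturally a formal representation of $\Pi$.
\end{lemma}

\begin{proof}
The cone of $t\colon Q\to Q$ is perverse. So $t$ is a monomorphism on $\pH^0(Q)$ and an epimorphism on $\pH^i(Q)$ for $i\ne0$. A nonzero perverse sheaf is a shifted nonzero local system on some open subset of its support. Hence $\pH^i(Q)=0$ for $i\ne0$ by Nakayama's lemma.

The perfect complex $R\Gamma(A,Q)$ has reduction concentrated in degree $0$, so it is a free module. The quotient $Q/t^m$, viewed as a perverse sheaf over $\bbC$, is an iterated extension of copies of $Q/t$. So it lies in $\cS$, and $\Pi$ acts on $\omega(Q/t^m)=\omega(Q)/t^m$.
\end{proof}

\begin{lemma}\label{lem:torsion}
Restriction of scalars is an equivalence from perverse sheaves over $\cO$ killed by a power of $t$ to pairs $(P,\tau)$, where $P\in\Perv(A,\bbC)$ and $\tau$ is a nilpotent endomorphism of $P$.
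\end{lemma}

\begin{proof}
The endomorphism $t-\tau$ of $P\otimes_\bbC\cO$ divides a power of $t$. So it is a monomorphism, and its cokernel $E(P,\tau)$ is killed by a power of $t$. The adjunction between extension and restriction of scalars gives natural maps $P\to E(P,\tau)$ and $E(Q,t)\to Q$. They are isomorphisms on stalks, because
\[
0\longrightarrow X\otimes_\bbC\cO\xrightarrow{\ t-\tau\ }X\otimes_\bbC\cO\longrightarrow X\longrightarrow0
\]
is exact for every finite dimensional vector space $X$ with a nilpotent endomorphism $\tau$.
\end{proof}

\begin{proposition}\label{prop:equivalence}
The functor $\omega$ is a tensor equivalence from lattices to formal representations of $\Pi$, and it commutes with duals.
\end{proposition}

\begin{proof}
For lattices $Q$ and $Q'$, the natural map
\[
(Q/t^m)*_\bbC(Q'/t^m)\longrightarrow(Q*_\cO Q')/t^m
\]
is a morphism in $\cS$. Hence the K\"unneth isomorphism $\omega(Q)\otimes_\cO\omega(Q')\simeq\omega(Q*_\cO Q')$ is equivariant, and $\omega$ is a tensor functor. The complex $R\Hom(Q,Q')$ is perfect over the complete ring $\cO$, so
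\[
\Hom(Q,Q')=\varprojlim_m\Hom(Q,Q'/t^m)=\varprojlim_m\Hom(Q/t^m,Q'/t^m).
\]
By Lemma \ref{lem:torsion}, it follows that $\omega$ is fully faithful.

Next, let $X$ be a formal representation. By Lemma \ref{lem:torsion}, the quotients $X/t^m$ define a tower $(Q_m)$ of perverse sheaves over $\cO$. Each $Q_m$ is an iterated extension of copies of $Q_1$, so all of them are constructible for one algebraic stratification. Choose a finite triangulation refining it, and let $Q$ be a homotopy limit of the tower in the derived category of representations of the poset of simplices. The stalk cohomology modules of the $Q_m$ have finite length. By the Mittag-Leffler condition, those of $Q$ are their inverse limits. In particular they are $t$-adically separated, and the cohomology sheaves of $Q$ are locally constant along the strata.

Since $\bbC$ is a perfect $\cO$-module, $Q\otimes^L_\cO\bbC$ is likewise a homotopy limit of the $Q_m\otimes^L_\cO\bbC$. The latter has perverse cohomology $Q_1$ in degree $0$ and $\ker(t\colon Q_m\to Q_m)$ in degree $-1$. The transition maps on these kernels are zero. Passing to the limit in the long exact sequences of stalks, we obtain $Q\otimes^L_\cO\bbC\simeq Q_1$.

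Thus the stalk cohomology modules of $Q$ are separated and finite dimensional modulo $t$, hence finitely generated. So $Q$ is a lattice. The map $Q/t^m\to Q_m$ is an isomorphism modulo $t$, hence an epimorphism. Both sides have the same length, so it is an isomorphism. Therefore $\omega(Q)\simeq X$.

Finally, $Q^\vee$ represents the functor $\Hom(-*Q,\one)$ by Verdier duality, so the equivalence commutes with duals.
\end{proof}

The same statements hold over $\cO_d\coloneqq\bbC[\![t^{1/d}]\!]$. They are compatible with extension of scalars, since $Q/t^m\to(Q\otimes_\cO\cO_d)/t^m$ is a morphism in $\cS$.

\begin{lemma}\label{lem:sub}
Let $Q$ be a lattice and $P\subset Q\otimes\bbK$ a perverse subsheaf. For some $d$, there is an exact sequence
\[
0\longrightarrow Q'\longrightarrow Q\otimes\cO_d\longrightarrow Q''\longrightarrow0
\]
of lattices over $\cO_d$ with $Q'\otimes\bbK=P$.
\end{lemma}

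\begin{proof}
On a finite triangulation, $P$ and its inclusion are given by finitely many matrices. So they are defined over some $\bbC(\!(t^{1/d})\!)$, and after renaming the uniformizer we may assume $d=1$.

We claim that for every perverse sheaf $Y$ over $\cO$, the composition factors of $Y[1/t]$ admit forms over $\cO$. Let $j$ be the inclusion of a smooth connected affine open subset of the support, on which $Y$ is a shifted local system. Filter $j^*Y$ by shifted local systems, with graded pieces $\cE$ such that $\cE[1/t]$ is simple or zero. Then $j_!$ is exact, and $(j_{!*}\cE)[1/t]$ is simple or zero. The kernels and cokernels of $j_!j^*Y\to Y$ and $j_!\cE\to j_{!*}\cE$ have smaller support. So the claim follows by noetherian induction.

Morphisms in $D^b_c(A,\cO)$ commute with inverting $t$. Hence an extension of perverse sheaves which admit forms over $\cO$ also admits one. By the claim, $P$ has a form over $\cO$, and a multiple of the inclusion maps this form to $Q$. Let $Q''$ be the quotient of the cokernel by its largest subobject killed by a power of $t$, and let $Q'$ be the kernel of $Q\to Q''$. Then $t$ is a monomorphism on $Q'$ and $Q''$, and $0\to Q'/t\to Q/t\to Q''/t\to0$ is exact. Since $\cS$ is closed under subquotients, $Q'$ and $Q''$ are lattices.
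\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebraize}]
Let $\cS'\subset\Perv(A,\bbK)$ be the full subcategory of objects isomorphic to $Q\otimes\bbK$ for a lattice $Q$ over some $\cO_d$. It is admissible by Lemmas \ref{lem:lattice} and \ref{lem:sub}. Let $\Pi'$ be its group.

For $W\in\Rep G$, the homomorphism $\rho$ makes $W\otimes\cO$ a formal representation. Let $Q_W$ be the corresponding lattice. By Proposition \ref{prop:equivalence}, the assignment $W\mapsto P_W\coloneqq Q_W\otimes\bbK$ is a tensor functor with $\omega(P_W)=W\otimes\bbK$. It therefore defines a homomorphism $\Pi'\to G_\bbK$.

By Chevalley's theorem, the image of $\Pi'$ is the stabilizer of a line in some $W\otimes\bbK$. This line is $\omega(P)$ for a subobject $P\subset P_W$. By Lemma \ref{lem:sub}, it is spanned by a formal subrepresentation $\omega(Q')\subset W\otimes\cO_d$. So its stabilizer contains $\rho(\Pi(\bbC))$. Since $\rho$ is dense, $\Pi'\to G_\bbK$ is surjective. Thus $\Rep G_\bbK$ is a full tensor subcategory of $\cS'$ closed under subquotients (see \cite[Proposition 2.21]{DM}), and so it is admissible.

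The field $\bbK$ is algebraically closed, of characteristic zero, and of the cardinality of the continuum. Hence it is isomorphic to $\bbC$. As $G$ and its representations are defined over $\bbQ$, transporting the coefficients along such an isomorphism shows that $G$ occurs on $A$.

The stalks of $Q_W$ are perfect complexes, so $Q_W\otimes\bbK$ and $Q_W\otimes^L\bbC$ have the same stalkwise Euler characteristics. The support of a perverse sheaf is the closure of the set where this function is nonzero.
\end{proof}

\section{Deformations with dense image}\label{sec:dense}

In this section, we return to the configurations of Definition \ref{def:config} and produce the homomorphisms required by Theorem \ref{thm:algebraize}.

Let $G$ be $E_6$ in case (a), $E_7$ in case (b), and $E_8$ in cases (c) and (d). The subgroups of maximal rank
\[
(\SL_6\times\SL_2)/\mu_2\subset E_6,\qquad\SL_8/\mu_2\subset E_7,\qquad\SL_9/\mu_3\subset E_8
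\]
give a homomorphism $\iota\colon G_0\to G$ with finite kernel. In (a), the factor $\bbG_m$ maps to the diagonal torus of $\SL_2$, and we write $z\coloneqq\omega(\delta_b)$ for its standard character. Put $\fm\coloneqq\omega(M)$. The Lie algebra of $G$ decomposes under $G_0$ as
\begin{equation}\label{eq:branching}
\fg=\begin{cases}
\fg_0\oplus\fm\oplus\fm^\vee\oplus z^2\oplus z^{-2}&\text{in (a)},\\
\fg_0\oplus\fm,\quad\text{where }\fm\simeq\fm^\vee,&\text{in (b)},\\
\fg_0\oplus\fm\oplus\fm^\vee&\text{in (c) and (d)}
\end{cases}
\end{equation}
(see \cite{BdS,MP}). The summands other than $\fg_0$ are irreducible and pairwise non-isomorphic. In each case $\fg$ is generated by $\fg_0$, $\fm$ and $\fm^\vee$. Moreover, $\mathfrak{sl}_9$ is a maximal subalgebra of $\mathfrak e_8$.

Let $\rho_0\colon\Pi\to G$ be the composition of the projection $\Pi\to G_0$ with $\iota$.

\begin{theorem}\label{thm:dense}
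In each of the four configurations, $\rho_0$ lifts to a dense homomorphism $\rho\colon\Pi\to G(\cO)$.
\end{theorem}

The theorem follows from Propositions \ref{prop:unobstructed} and \ref{prop:obstructed} below.

\subsection{The deformation ring}

For a complete noetherian local $\bbC$-algebra $B$ with residue field $\bbC$, let $\Def(B)$ be the set of lifts $\rho\colon\Pi\to G(B)$ of $\rho_0$ whose restriction to $G_0$ is $\iota$. Let $\Def_0(B)\subset\Def(B)$ consist of the lifts with values in $\iota(G_0)(B)$.

\begin{lemma}\label{lem:ring}
The functor $\Def$ has tangent space $H^1(\Pi,\fg)$. It is represented by a quotient $R$ of a power series ring in $\dim H^1(\Pi,\fg)$ variables by at most $\dim H^2(\Pi,\fg)$ elements. The subfunctor $\Def_0$ is represented by a quotient $R_0$ of $R$, which is a power series ring in $2g+s-1$ variables.
\end{lemma}

\begin{proof}
The tangent space consists of the cocycles $\Pi\to\fg$ that vanish on $G_0$. It maps onto $H^1(\Pi,\fg)$ because $G_0$ is reductive, and injectively because $\fg^{G_0}=\fg^\Pi$. It is finite dimensional by Lemma \ref{lem:admissible}(2). Since $\Def$ commutes with fiber products of Artin rings, it is pro-representable by \cite[Theorem 2.11]{Sch}.

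Let $B'\to B$ be a surjection of Artin rings whose kernel $I$ is killed by the maximal ideal. The extension
\[
1\longrightarrow\fg\otimes I\longrightarrow G(B')\longrightarrow G(B)\longrightarrow1
\]
has a section as a map of varieties. So its pullback along $\rho\in\Def(B)$ defines a class in $H^2(\Pi,\fg)\otimes I$, which is functorial and vanishes if and only if $\rho$ lifts to $G(B')$. As $H^1(G_0,\fg)=0$, any lift is conjugate under $\fg\otimes I$ to an element of $\Def(B')$. Thus $H^2(\Pi,\fg)$ is a complete obstruction space for $\Def$, and its dimension bounds the number of relations as in \cite[\S 1.6]{Maz}.

The same argument applies to $\iota(G_0)$ in place of $G$, and Lemma \ref{lem:costalk}(1) gives the structure of $R_0$. The map $R\to R_0$ is surjective because it is injective on tangent spaces.
\end{proof}

\begin{lemma}\label{lem:notdense}
If $\rho\in\Def(\cO)$ is not dense, then it has values in $G'(\cO)$ for a connected complex subgroup $G'$ with $\iota(G_0)\subset G'\subsetneq G$.
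\end{lemma}

\begin{proof}
Let $Z\subsetneq G_\bbK$ be the Zariski closure of $\rho(\Pi(\bbC))$. It contains $\iota(G_0)$, and hence a maximal torus of $G$ defined over $\bbC$. So its Lie algebra is the sum of a Cartan subalgebra and some root spaces. It follows that $Z^\circ=G'_\bbK$ for a connected complex subgroup $G'$, and that $G'$ is the identity component of its normalizer $N$ in $G$.

Every element of $\rho(\Pi(\bbC))$ lies in $N(\bbK)\cap G(\cO)=N(\cO)$, and its reduction lies in $G'$. As the spectrum of $\cO$ is connected, the element lies in $G'(\cO)$.
\end{proof}

\subsection{The unobstructed cases}

\begin{proposition}\label{prop:unobstructed}
In cases \textup{(a)}, \textup{(b)} and \textup{(c)}, the set $\Def(\cO)$ contains a dense homomorphism.
\end{proposition}

\begin{proof}
The characters $z^{\pm2}$ in \eqref{eq:branching} correspond to skyscraper sheaves away from the origin, so all their $h^i$ vanish. Hence Lemma \ref{lem:admissible}(2), Lemma \ref{lem:costalk}(1) and Proposition \ref{prop:table} give
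\[
H^2(\Pi,\fg)=0,\qquad H^1(\Pi,\fm)\ne0,\qquad H^1(\Pi,\fm^\vee)\ne0.
\]
So $R$ is a power series ring, and there is $\rho\in\Def(\cO)$ whose first order term $c\colon\Pi\to\fg$ has nonzero components in $\fm$ and in $\fm^\vee$.

Suppose that $\rho$ has values in $G'(\cO)$, where $G'\supset\iota(G_0)$. Then $c$ has values in the Lie algebra $\fg'$ of $G'$, which is the sum of $\fg_0$ and some of the other summands in \eqref{eq:branching}. Therefore $\fg'$ contains $\fm$ and $\fm^\vee$, and so $\fg'=\fg$. We conclude by Lemma \ref{lem:notdense}.
\end{proof}

\subsection{The group $E_8$ on a plane quartic}

We now consider case (d). Here $\dim H^1(\Pi,\fg)=10+1+1$ and $\dim H^2(\Pi,\fg)\le2$. By Lemma \ref{lem:ring}, we can write
\begin{equation}\label{eq:presentation}
R\simeq\bbC[\![u_1,\dots,u_{12}]\!]/(f_1,f_2),\qquad R_0=R/I\simeq\bbC[\![v_1,\dots,v_{10}]\!].
\end{equation}
The prime ideal $I$ is nonzero, since $R$ has a tangent space of dimension $12$. We will show that $I$ is not nilpotent. The point is that the classes in $H^1(\Pi,\fm\oplus\fm^\vee)$ come from the relation $\lambda_{x_1}\lambda_{x_2}\lambda_{x_3}=1$, which can be destroyed inside $\Def_0$.

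\begin{lemma}\label{lem:arc}
There is $\sigma\in\Def_0(\cO)$ such that every lift of $\sigma$ to $\Def(\cO[\epsilon])$, where $\epsilon^2=0$, lies in $\Def_0(\cO[\epsilon])$.
\end{lemma}

\begin{proof}
Choose a homomorphism $\psi\colon H_1(U,\bbZ)\to\bbZ$ with value $1$ on the loop around $x_1$, value $-1$ on the loop around $y_1$, and value $0$ on the loops around the other points of $S$. Let $L_t$ be the twist of $L\otimes\cO$ by the character $(1+t)^\psi$. Then
\[
V_t\coloneqq a_{1!}L_t[1]=a_{1*}L_t[1]
\]
is a lattice with reduction $V$. As $G_0$ is reductive, we can identify $\omega(V_t)$ with $\omega(V)\otimes\cO$ equivariantly for $G_0$. The determinant of $\omega(V_t)$ is a character $\Pi\to1+t\cO$, which is trivial because $H^1(\Pi,\bbC)=\Hom(\one,\one[1])=0$. We obtain a homomorphism $\Pi\to\SL_9(\cO)$. Let $\sigma\in\Def_0(\cO)$ be its composition with $\iota$.

The adjoint action through $\sigma$ preserves the decomposition
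\[
\fg\otimes\cO=(\fg_0\otimes\cO)\oplus X,\qquad X\coloneqq(\fm\oplus\fm^\vee)\otimes\cO.
\]
By Proposition \ref{prop:equivalence} and the analogue of \eqref{eq:wedge} over $\cO$, the formal representation $X$ corresponds to the lattice
\[
a_{3*}L_t^{(3)}[3]\ \oplus\ (-1)^*a_{3*}(L_t^{-1})^{(3)}[3].
\]
So Lemmas \ref{lem:admissible}(2) and \ref{lem:costalk}(2) give
\[
H^1(\Pi,X/t^m)=H^0\big(F,L_t^{(3)}/t^m\big)\oplus H^0\big(F,(L_t^{-1})^{(3)}/t^m\big).
\]
By Remark \ref{rem:monodromy}, the monodromy of $L_t^{(3)}$ on $F\simeq\bbG_m$ is $1+t$. Hence $H^1(\Pi,X/t^m)$ is killed by $t$ for every $m$.

A lift of $\sigma$ to $\Def(\cO[\epsilon])$ has the form $(1+\epsilon c)\sigma$, where $c\colon\Pi\to\fg\otimes\cO$ is a cocycle vanishing on $G_0$. Let $c'$ be its component in $X$. Modulo $t^m$, the cocycle $tc'$ is the coboundary of an element of $X/t^m$. This element is fixed by $G_0$, so it is zero. Thus $tc'=0$, and $c'=0$ because $X$ is free. So the lift has values in $\iota(G_0)$.
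\end{proof}

\begin{lemma}\label{lem:conormal}
The $R_0$-module $I/I^2$ is torsion.
\end{lemma}

\begin{proof}
Regard $\cO$ as an $R_0$-algebra through $\sigma$. If the finitely generated module $I/I^2$ is not torsion, then it is supported at every prime of $R_0$. So $(I/I^2)\otimes_{R_0}\cO$ has positive rank, and there is a nonzero $R_0$-linear map $\varphi\colon I/I^2\to\cO$.

Since $R_0$ is a power series ring, the surjection $R/I^2\to R_0$ has a ring section, and $R/I^2=R_0\oplus I/I^2$. The map $(u,v)\mapsto\sigma(u)+\epsilon\varphi(v)$ then defines a local homomorphism $R\to\cO[\epsilon]$ which lifts $\sigma$ and does not kill $I$. This contradicts Lemma \ref{lem:arc}.
\end{proof}

\begin{proposition}\label{prop:obstructed}
In case \textup{(d)}, the set $\Def(\cO)$ contains a dense homomorphism.
\end{proposition}

\begin{proof}
Suppose that $I$ is nilpotent. Then $I$ is the only minimal prime of $R$, and $\dim R=10$. By \eqref{eq:presentation}, the ring $R$ is a complete intersection, so it has no embedded primes. Therefore $R\to R_I$ is injective. But $IR_I=0$ by Lemma \ref{lem:conormal} and Nakayama's lemma. So $I=0$, a contradiction.

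Hence $I$ is not nilpotent. The punctured spectrum of a noetherian local ring is Jacobson, so there is a prime $\mathfrak p\not\supset I$ with $\dim R/\mathfrak p=1$. The normalization of $R/\mathfrak p$ is isomorphic to $\cO$, and we obtain $\rho\in\Def(\cO)\setminus\Def_0(\cO)$. Since $\mathfrak{sl}_9$ is maximal in $\mathfrak e_8$, Lemma \ref{lem:notdense} shows that $\rho$ is dense.
\end{proof}

This proves Theorem \ref{thm:dense}. We deduce the following precise form of Theorem \ref{thm:intro1}.

\begin{theorem}\label{thm:jacobians}
In each of the four configurations, $G$ occurs on $J$, and the support of $P_\fg$ contains $C-C$. In cases \textup{(a)}, \textup{(b)} and \textup{(c)}, there is a faithful irreducible representation $W$, of dimension $27$, $56$ and $248$ respectively, such that $P_W$ is the intermediate extension of an irreducible local system of rank $1$, $2$ and $2$ respectively on a dense open subset of a theta divisor.
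\end{theorem}

\begin{proof}
The group $G$ occurs by Theorems \ref{thm:dense} and \ref{thm:algebraize}. The representation $\rho_0^*\fg$ contains the nontrivial summand of $V*V^\vee$, whose support is $C-C$. This gives the first assertion.

By the branching rules \cite{MP}, there are faithful irreducible representations $W$ of the stated dimensions for which $\rho_0^*W$ corresponds to
\begin{gather*}
\wedge^2V\oplus(V^\vee*\delta_b)\oplus(V^\vee*\delta_{-b})\quad\text{in (a)},\qquad
\wedge^2V\oplus\wedge^2V^\vee\quad\text{in (b)},\\
\wedge^3V\oplus\wedge^3V^\vee\oplus(V*V^\vee)/\one\quad\text{in (c)}.
\end{gather*}
The map $a_{g-1}$ is birational onto a dense subset of a theta divisor $\Theta$. By \eqref{eq:wedge}, the perverse sheaf $\wedge^{g-1}V$ has support $\Theta$ and generic rank one. In (b) and (c), the class $(g-1)e$ is a theta characteristic, so $\Theta=-\Theta$ is also the support of $\wedge^{g-1}V^\vee$. The remaining summands have supports of smaller dimension. Since $P_W$ is simple, the second assertion follows from the last statement of Theorem \ref{thm:algebraize}.
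\end{proof}

\begin{remark}
The Jacobians in case (c) form a locus of dimension $8$ in the moduli space of principally polarized abelian fourfolds. The non-simple fourfolds form a countable union of subvarieties of dimension at most $7$. So $E_8$ occurs on simple abelian fourfolds.
\end{remark}

\section{From Jacobians to their quotients}

In this section, we push the perverse sheaves of Theorem \ref{thm:jacobians} forward and prove Theorem \ref{thm:intro2}.

\begin{proposition}\label{prop:quotient}
Let $f\colon A'\to A$ be a surjective homomorphism of complex abelian varieties with kernel $N$. Let $G$ be a connected group with simple Lie algebra $\fg$ which occurs on $A'$. If the support of $P_\fg$ is not contained in $N$, then $G$ occurs on $A$.
\end{proposition}

\begin{proof}
Let $\cT\simeq\Rep G$ be the given admissible subcategory on $A'$. Its objects supported in $N$ are closed under direct sums, subquotients, convolution and duals. So they are the representations of a quotient of $G$. Every nontrivial quotient of $G$ acts on $\fg$. Hence $\one$ is the only simple object of $\cT$ supported in $N$.

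Let $i\colon N\hookrightarrow A'$ be the inclusion. The category $\cT$ has countably many isomorphism classes, and every character of $\pi_1(N^\circ)$ extends to $\pi_1(A')$. We apply Theorem \ref{thm:known}(1) on $A'$ and on the components of $N$. Avoiding countably many proper closed subsets, we find a character $\chi$ of $\pi_1(A')$ such that for all $P\in\cT$:
\begin{enumerate}[wide]
\item the complex $\Phi(P)\coloneqq f_*(P\otimes L_\chi)$ is perverse, with cohomology only in degree $0$;
\item the perverse sheaves $\pH^j(i^!P)\otimes L_\chi$ on $N$ have cohomology only in degree $0$, for all $j$.
\end{enumerate}
By base change and (2),
\[
\Hom(\one,\Phi(P))=H^0(N,i^!P\otimes L_\chi)=H^0\big(N,\pH^0(i^!P)\otimes L_\chi\big).
\]
Now $\pH^0(i^!P)$ is the largest subobject of $P$ supported in $N$. So this group vanishes for every simple $P\not\simeq\one$ in $\cT$.

Since $\cT$ is semisimple and $\Phi(\one)=\one$, the map $\Hom(\one,P)\to\Hom(\one,\Phi(P))$ is bijective for all $P\in\cT$. As $\Phi$ is a tensor functor, rigidity implies that it is fully faithful. Each $\Phi(P)$ is semisimple by Theorem \ref{thm:known}(3), so $\Phi$ sends simple objects to simple objects. Its essential image is therefore closed under subquotients, and it is admissible by (1).
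\end{proof}

\begin{theorem}\label{thm:main}
The groups $E_6$, $E_7$ and $E_8$ occur on every complex abelian variety $A$ of dimension two or three. Each of them, and each of their adjoint quotients, is the Tannaka group of a simple perverse sheaf on $A$.
\end{theorem}

\begin{proof}
Let $B$ be $A$ if $\dim A=3$, and the product of $A$ with an elliptic curve otherwise. Then $B$ is isogenous to a principally polarized threefold, given by a point of the Siegel upper half space. The orbit of this point under $\mathrm{Sp}_6(\bbQ)$ is dense, and it consists of abelian varieties isogenous to $B$. By the Torelli theorem and a dimension count, the period points of smooth plane quartics contain a nonempty open subset of the Siegel space. So there are a smooth plane quartic $C$ with Jacobian $J$ and a surjective homomorphism $f\colon J\to A$.

By cases (a), (b) and (d) of Theorem \ref{thm:jacobians}, each of the three groups occurs on $J$, and the support of $P_\fg$ contains $C-C$. This surface generates $J$, so it is not contained in $\ker f$. By Proposition \ref{prop:quotient}, the three groups occur on $A$. For the last assertion, take $P_W$, where $W$ is a faithful irreducible representation or the adjoint representation.
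\end{proof}

\end{document}
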